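# Irregular polyads in uniform hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Terry and Wolf showed that a hereditary property of 3-graphs has regular decompositions with linear error exactly when it omits the functional order property, and conjectured an analogue in every uniformity. We prove this conjecture with sharp bounds. For an $\mathrm{NFOP}_k$ property of $(k+1)$-graphs with tree dimension $d$, it suffices to use $O(\epsilon^{-(d+1)})$ classes of $k$-tuples, and the whole decomposition has size at level $k$ of the Ackermann hierarchy. Both the exponent and the level are optimal. Along the way, we improve the bound for 3-graphs of bounded $\mathrm{VC}_2$-dimension from a double tower to a single tower. We also prove the conjecture of Terry and Wolf that the hyperplane and Green–Sanders examples require non-binary error in every uniformity.

## 1. Introduction

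Szemerédi's regularity lemma describes any large graph by a bounded vertex partition in which most pairs of parts look random. In general, neither the exceptional pairs nor the tower-type number of parts can be avoided. For hereditary graph properties, both are governed by forbidden configurations. Bounded VC-dimension gives polynomial bounds [AFN], and Malliaris and Shelah [MS] showed that the exceptional pairs disappear when large half-graphs are forbidden.

A regular decomposition of a 3-graph partitions the pairs of vertices as well, and its basic units are triads. It has *linear error* if the irregular triads lie over a small proportion of the triples of vertex classes. The following is the main theorem of [TW].

**Theorem 1.1 (Terry–Wolf).** *A hereditary 3-graph property admits linear error if and only if it is $\mathrm{NFOP}_2$.*

The proof passes through the full 3-graph regularity lemma and a strong form of stable graph regularity. It gives at best wowzer-type bounds, and no polynomial bound on the number of classes of pairs. Terry and Wolf conjectured that the theorem extends to $(k+1)$-graphs. Our main result confirms this and determines the bounds. Precise statements are in Section 2.

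**Theorem 1.2 (informal).** *Let $k\ge2$. A hereditary property of $(k+1)$-graphs is $\mathrm{NFOP}_k$ if and only if its irregular polyads can be confined to a small set described by data of arity at most $k-1$. In that case $O(\epsilon^{-(d+1)})$ classes of $k$-tuples suffice, where $d$ is the tree dimension, and the decomposition has size at most $\mathrm{Ack}_k(\epsilon^{-O(1)})$. Neither $d+1$ nor the index $k$ can be lowered.*

The bounds are new even for 3-graphs. The closest results concern bounded $\mathrm{VC}_2$-dimension, a weaker hypothesis under which the irregular triads cannot be controlled. In that setting, Terry [T1] obtained polynomially many classes of pairs, with a wowzer-type number of vertex classes. Gishboliner, Shapira and Wigderson [GSW] reduced the number of vertex classes to $\mathrm{Tw}(\mathrm{Tw}(\epsilon^{-O(1)}))$, against Terry's lower bound $\mathrm{Tw}(\epsilon^{-\Omega(1)})$ [T2]. Theorem 2.8 closes this gap. The model theory of $\mathrm{NFOP}_k$ is developed in [ACT], and stronger forms of higher arity stability are studied in [CT2].

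Several ideas below come from earlier work. The reduced matrix of colors against corners is from [TW], and the extraction of good sets is from [MS]. For graphs, Coregliano and Jeronimo [CJ] showed that $d+1$ is the correct exponent for good equipartitions in terms of the Littlestone dimension. Our example in Section 6.3 is a higher arity counterpart of this. The Ackermann lower bound is a reduction to the theorem of Moshkovitz and Shapira [MoS], using a dummy vertex class as in [T2].

## 2. Formal statements of problems and results

Throughout, $k\ge2$ and $H=(V,E)$ is a $(k+1)$-graph. We also write $E$ for its indicator function on $V^{k+1}$, which vanishes on tuples with a repetition. Set $\mathrm{Ack}_1(x)=2^x$, and let $\mathrm{Ack}_{j+1}(x)$ be the $\lceil x\rceil$-fold iterate of $\mathrm{Ack}_j$ at $1$. Thus $\mathrm{Ack}_2=\mathrm{Tw}$. Implied constants may depend on $k$ and on the hereditary property.

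### 2.1. Quasirandomness and regularity

A *cylinder set* in $X_1\times\dots\times X_j$ is a set $D_1\cap\dots\cap D_j$, where membership in $D_i$ does not depend on the $i$th coordinate. Put $\|g\|_\square=\max_D|\mathbb E\,g1_D|$, the maximum taken over cylinder sets. A coloring $\chi$ with $\ell$ colors is *$\eta$-uniform* if $\|1_{\chi=a}-1/\ell\|_\square\le\eta$ for every color $a$.

**Definition 2.1.** An *$\eta$-uniform decomposition* of $V$ consists of an equipartition $V_1,\dots,V_t$ and, for each $I\subseteq[t]$ with $2\le|I|\le k$, an $\eta$-uniform coloring $\chi_I$ of $V_I=\prod_{i\in I}V_i$ with $\ell_{|I|}$ colors. We write $\ell=\ell_k$ and $\Lambda=\ell_2\cdots\ell_k$. The *size* of the decomposition is $M=t\Lambda$.

A tuple is *crossing* if its vertices lie in distinct classes. We regard a crossing tuple as an element of some $V_J$. We need four kinds of subsets of $V_J$.

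- Prescribing the colors of all subtuples of size at most $k-1$ gives a *face* if $|J|=k$, and a *base* if $|J|=k+1$.
- Prescribing the colors of all subtuples of size at most $k$ gives a *top cell* if $|J|=k$, and a *polyad* if $|J|=k+1$.

A base has $k+1$ faces and is divided into $\ell^{k+1}$ polyads. For $k=2$, faces and bases are products of two and three vertex classes, and polyads are triads.

**Definition 2.2.** Let $d_P$ be the density of $E$ on a polyad $P$. We call $P$ *$\epsilon$-regular* if
$$\big||E\cap P\cap D|-d_P|P\cap D|\big|\le\epsilon|P|$$
for all cylinder sets $D$, and *$\epsilon$-homogeneous* if $\min\{d_P,1-d_P\}\le\epsilon$. A base is $\epsilon$-regular, or $\epsilon$-homogeneous, if **all** of its polyads are.

An $\epsilon$-homogeneous polyad is $\epsilon$-regular.

**Definition 2.3.** A decomposition has *$(\epsilon,\delta)$-base error* if all but $\delta|V|^{k+1}$ tuples of $V^{k+1}$ lie in $\epsilon$-regular bases. It has *$(\epsilon,\delta)$-face error* if there is a set of faces covering all but $\delta|V|^k$ tuples of $V^k$, such that every base whose faces all belong to this set is $\epsilon$-regular.

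A hereditary property $\mathcal H$ *admits base error* if for all $\epsilon,\delta>0$ and all non-increasing $\eta:\mathbb N\to(0,1]$ there is $M_0$ with the following property. Every sufficiently large $H\in\mathcal H$ has an $\eta(M)$-uniform decomposition of size $M\le M_0$ with $(\epsilon,\delta)$-base error. Admitting face error is defined in the same way.

For $k=2$, these are the linear and binary error of [TW]. There the uniformity parameter may depend only on $\ell$. Our positive results allow dependence on $M$, which is stronger. Our negative results, except Theorem 2.7(b), assume only a bound independent of $t$.

### 2.2. The functional order property

A *matrix* is a map $G:A\times B\to\{0,1,*\}$, with rows $A$ and columns $B$.

**Definition 2.4.** Given $f:[n]^k\to A$, an *$f$-copy* of $G$ in $H$ consists of vertices $x^i_j$ $(i\in[k],\,j\in[n])$ and $z_b$ $(b\in B)$, not necessarily distinct, such that
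$$E(x^1_{j_1},\dots,x^k_{j_k},z_b)=G(f(j_1,\dots,j_k),b)$$
whenever the right side is not $*$. The $k$ sets $\{x^i_j:j\in[n]\}$ are the *sides* of the copy. We say $\mathcal H$ *encodes* $G$ if for all $n$ and $f$, some member of $\mathcal H$ contains an $f$-copy of $G$.

The property $\mathcal H$ has $\mathrm{FOP}_k$ if it encodes the half-graph $G(a,b)=1_{b\le a}$ on $[m]\times[m]$ for every $m$. Otherwise it is $\mathrm{NFOP}_k$. This is one of the equivalent definitions in [ACT, Section 2.1], and it agrees with [TW] when $k=2$. (The definition printed in [TW] for general $k$ fixes the sides and lets the $z_b$ depend on $f$. Read literally, it describes unbounded $\mathrm{VC}_k$-dimension, so we follow [ACT].)

The *tree* $\mathsf T_D$ has rows $\lambda\in\{0,1\}^D$ and columns $\sigma\in\{0,1\}^{<D}$. Its entry is the digit of $\lambda$ following $\sigma$ if $\sigma$ is an initial segment of $\lambda$, and $*$ otherwise. The *rank* of a nonempty set of rows of $G$ is the largest $D$ for which some of these rows, together with some columns, agree with $\mathsf T_D$ at all its entries other than $*$. The *tree dimension* $d(\mathcal H)$ is the supremum of the $D$ for which $\mathcal H$ encodes $\mathsf T_D$.

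Finally, $\mathcal H$ has *bounded $\mathrm{VC}_k$-dimension* if for some $u$, some array $[u]^{k+1}\to\{0,1\}$ is not of the form $j\mapsto E(a^0_{j_0},\dots,a^k_{j_k})$ in any member of $\mathcal H$. This holds whenever $d(\mathcal H)<\infty$.

### 2.3. Statements of results

**Theorem 2.5.** *For a hereditary property $\mathcal H$ of $(k+1)$-graphs, the following are equivalent:*

1. *$\mathcal H$ is $\mathrm{NFOP}_k$;*
2. *$d(\mathcal H)<\infty$;*
3. *$\mathcal H$ admits base error.*

**Theorem 2.6.** *Suppose $d=d(\mathcal H)<\infty$. For all $\epsilon,\delta\in(0,1/2)$ and non-increasing $\eta$, there is $M_0$ such that the following holds. Every sufficiently large $H\in\mathcal H$ has an $\eta(M)$-uniform decomposition of size $M\le M_0$ with*
$$\ell=\big\lceil(16k/\epsilon)^{d+1}\big\rceil,$$
*in which all but $\delta|V|^{k+1}$ tuples lie in $\epsilon$-homogeneous bases. If $\eta(m)\ge(\epsilon\delta/m)^C$ for all $m$, then $M_0\le\mathrm{Ack}_k\big((\epsilon\delta)^{-O_C(1)}\big)$.*

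Note that $\ell$ depends on neither $\delta$ nor $\eta$.

**Theorem 2.7.** *For every $d\ge1$ there are a property $\mathcal H_d$ with $d(\mathcal H_d)=d$ and constants $c,C>0$ such that the following hold for $0<\epsilon<c$.*

*(a) For every $M_0$, there are arbitrarily large $H\in\mathcal H_d$ for which every $(\epsilon/\Lambda)^C$-uniform decomposition of size at most $M_0$ with $(\epsilon,c)$-base error has $\ell\ge c\,\epsilon^{-(d+1)}$.*

*(b) There are arbitrarily large $H\in\mathcal H_d$ for which every $(\epsilon/M)^C$-uniform decomposition with $(\epsilon,\epsilon)$-base error has $M\ge\mathrm{Ack}_k(c\log(1/\epsilon))$.*

The proof of Theorem 2.6 also gives the following.

**Theorem 2.8.** *Suppose $\mathcal H$ has bounded $\mathrm{VC}_k$-dimension, $\epsilon\in(0,1/2)$, and $\eta$ is non-increasing with $\eta(m)\ge(\epsilon/m)^C$. Then every sufficiently large $H\in\mathcal H$ has an $\eta(M)$-uniform decomposition of size $M\le\mathrm{Ack}_k(\epsilon^{-O_C(1)})$ in which all but $\epsilon|V|^{k+1}$ tuples lie in $\epsilon$-homogeneous polyads.*

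Our last result concerns two partite $(k+1)$-graphs. In $\mathrm{HP}(n)$, the parts are copies of $[n]$, and the edges are the tuples with $x_0<x_1+\dots+x_k$. In $\mathrm{GS}_p(n)$, for a prime $p\ge3$, the parts are copies of $\mathbb F_p^n$, and the edges are the tuples whose sum has first nonzero coordinate $1$. We say $H$ *contains* such a hypergraph if there are injections of its parts into $V$ that preserve edges and non-edges on transversal tuples.

**Theorem 2.9.** *Suppose the members of $\mathcal H$ contain $\mathrm{HP}(n)$ for all $n$, or contain $\mathrm{GS}_p(n)$ for some fixed $p$ and all $n$. Then $\mathcal H$ does not admit face error.*

This was proved for $k=2$ in [TW], and conjectured there in general. It shows that bases cannot be replaced by faces in Theorem 2.5.

### 2.4. Outline and remaining problems

Section 3 collects preliminaries. Section 4 proves Theorem 2.8, and Section 5 proves Theorem 2.6. Section 6 completes Theorem 2.5 and proves Theorem 2.7. Section 7 proves Theorem 2.9.

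For $k=2$ and $\delta=\epsilon$, the polynomial height of the tower in Theorem 2.6 is also necessary. Indeed, the examples of [T2], which add a dummy class to a graph, belong to $\mathcal H_d$. For $k\ge3$ we do not close the gap between $\log(1/\epsilon)$ and $\epsilon^{-O(1)}$ inside $\mathrm{Ack}_k$. The same gap occurs in [MoS]. We also do not characterize the properties that admit face error.

## 3. Preliminaries

**Lemma 3.1 (Counting).** *Let $(x_v)$ be independent uniform variables in finite sets, and let $\mathcal G$ be a family of sets of these variables. For $g\in\mathcal G$, let $\chi_g$ be an $\eta$-uniform coloring of the corresponding product with $\ell_g$ colors, and let $a_g$ be a color. Let $w$ be a product of $[0,1]$-valued functions, each depending on a set of variables that contains no member of $\mathcal G$. Then*
$$\mathbb E\Big[w\prod_{g\in\mathcal G}1_{\chi_g=a_g}\Big]=\mathbb E[w]\prod_{g\in\mathcal G}\ell_g^{-1}\pm|\mathcal G|\eta.$$

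*Proof.* Take $g\in\mathcal G$ maximal under inclusion, and fix the variables outside $g$. Every other factor omits a variable of $g$, so their product is an average of indicators of cylinder sets. Hence replacing $1_{\chi_g=a_g}$ by $1/\ell_g$ costs at most $\eta$. Now induct on $|\mathcal G|$. ∎

We will often color tuples at random.

**Fact 3.2 (Rounding).** *Consider boundedly many products, each of at least two sets of size $\Theta(n)$, and boundedly many colors. Color their elements independently, giving $x$ the color $a$ with probability $w_a(x)$. With probability $1-o(1)$, we have $\|1_{\chi=a}-w_a\|_\square=o(1)$ for all $a$. Moreover, for any fixed set of $j$-tuples, the number of its members with prescribed colors on their subtuples is within $o(n^j)$ of its expectation.*

The first statement follows from Hoeffding's inequality, since a product of $j$ sets has $2^{O(n^{j-1})}$ cylinder sets. The second follows from Chebyshev's inequality.

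A *slice* between two sets of vertices is the bipartite graph obtained from $E$ by fixing the other $k-1$ vertices.

**Lemma 3.3.** *Suppose $\mathcal H$ encodes $\mathsf T_D$, and each member of $\mathcal H$ comes with a partition into boundedly many labeled parts. Then there are a $\{0,1\}$-valued completion $G$ of $\mathsf T_D$ and labels $P_1,\dots,P_k$ with the following property. For every $f$, some member of $\mathcal H$ contains an $f$-copy of $G$ whose $i$th side lies in the part $P_i$.*

*If $D\ge1$, it follows that every bipartite graph occurs within a slice between any two of these parts.*

*Proof.* Let $A$ be the set of rows. We use the Nešetřil–Rödl theorem that finite ordered relational structures form a Ramsey class [NR]. Applied once for each element of $A$, it gives the following. For every $f':[n']^k\to A$ and every $q$, there is $F:[N]^k\to A$ such that every $q$-coloring of $[N]^k$ has a subgrid on which $F$ is a copy of $f'$ and the color depends only on the value of $F$.

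Given $n$, choose $f'$ containing every function $[n]^k\to A$ on a subgrid, and such that every index of every side occurs in a tuple with some fixed value $a_0$. Take an $F$-copy of $\mathsf T_D$. Color each grid tuple $x$ by the vector $(E(x,z_\sigma))_\sigma$ and by the labels of its vertices. The resulting subgrid gives a completion and labels that work for this $n$. There are finitely many choices, so one of them works for all $n$.

For the last statement, the root column takes both values, so we may choose $f$ to spell out any bipartite graph on two coordinates. ∎

**Corollary 3.4.** *$\mathcal H$ is $\mathrm{NFOP}_k$ if and only if $d(\mathcal H)<\infty$.*

*Proof.* By the theorem of Shelah and Hodges [H], a $\{0,1\}$-matrix of large rank contains a large half-graph, and a large half-graph has large rank. Combine this with Lemma 3.3. ∎

## 4. $\mathrm{VC}_k$-dimension and homogeneity

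We first approximate $E$ by polynomially many of its links. Chernikov and Towsner [CT1] proved such an approximation without bounds. Our proof combines the use of Zarankiewicz numbers in [CPT] with a leave-one-out argument in the spirit of [HLW]. We write $\mathbf H$ and $\mathbf I$ for entropy and mutual information, with natural logarithms.

**Proposition 4.1.** *Suppose $\mathcal H$ has bounded $\mathrm{VC}_k$-dimension, $H\in\mathcal H$ and $\nu\in(0,1/2)$. There is a coloring $\psi$ of $V^k$ with at most $\exp(\nu^{-O(1)})$ colors such that, on all but a $\nu$-fraction of $V^{k+1}$, the value $E(x)$ agrees with a function of the colors of the $k$-subtuples of $x$.*

*Proof.* Suppose an array of side $u$ is omitted. Let $\mathcal A$ be the set of arrays $j\mapsto E(a^0_{j_0},\dots,a^k_{j_k})$ on $[m]^{k+1}$ that occur in $H$. Viewed as a set system, $\mathcal A$ shatters no $u\times\dots\times u$ box. By a theorem of Erdős [E], a subset of $[m]^{k+1}$ containing no such box has $O(m^{k+1-c})$ elements, where $c=u^{-k}$. The Sauer–Shelah lemma then gives
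$$\log|\mathcal A|=O(m^{k+1-c}\log m).$$

Choose the $a^i_j$ independently and uniformly from $V$, and let $\xi$ be the resulting array. By the chain rule,
$$\sum_j\mathbf H\big(\xi_j\mid(\xi_{j'})_{j'\ne j}\big)\le\mathbf H(\xi)\le\log|\mathcal A|.$$
By symmetry all the summands are equal, so each is $O(m^{-c}\log m)$. This is at most $\nu$ for some $m=\nu^{-O(1)}$. Since $\min\{p,1-p\}$ is at most the entropy of a coin of bias $p$, the entry $\xi_{(m,\dots,m)}$ can be predicted from the others with error probability at most $\nu$.

Write $x_i=a^i_m$, and fix the remaining $a^i_j$ so that the error probability is still at most $\nu$. The entries with $j_i\neq m$ do not depend on $x_i$. They therefore define a coloring $\psi_i$ of $V^k$ with at most $2^{m^{k+1}}$ colors. Take $\psi=(\psi_0,\dots,\psi_k)$. ∎

It remains to regularize a coloring of $k$-tuples. The next statement is a version of the regular approximation lemma of Rödl and Schacht [RS], in the formalism of Elek and Szegedy [ES]. We iterate weak regularity as in [CF], and measure progress by entropy as in [Ta]. The use of entropy is what makes the bound depend on $\log N$ rather than $N$. In this proposition we allow $k=1$.

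**Proposition 4.2.** *Given $s$, $N$, $\nu\in(0,1/2)$ and a non-increasing $\eta$, there is $R_k=R_k(s,N,\nu,\eta)$ such that the following holds. Let $W_1,\dots,W_s$ be sufficiently large sets whose sizes differ by at most one. For each $e\in\binom{[s]}k$, let $\psi_e:W_e\to[N]$ be a coloring. Then there are $\ell_1,\dots,\ell_k$ with product $m\le R_k$, and $\eta(m)$-uniform colorings $\chi_f:W_f\to[\ell_{|f|}]$ for $1\le|f|\le k$, such that:*

- *the colorings with $|f|=1$ are equipartitions;*
- *each $\psi_e$ agrees with a function of $(\chi_f)_{f\subseteq e}$ on all but a $\nu$-fraction of $W_e$.*

*If $\eta(m)\ge(Am)^{-C}$ for all $m$, with $A\ge2$, then $R_k\le\mathrm{Ack}_k(y^{O_C(1)})$, where $y=s+\log N+1/\nu+\log A$.*

*Proof.* For $k=1$, sort each $W_i$ by color and cut it into $\lceil2N/\nu\rceil$ nearly equal blocks.

Let $k\ge2$. Put $L=\lceil3N/\nu\rceil$ and $\eta'(m)=\eta(Lm)$. A *system* $\mathcal B$ is a family of colorings of the sets $W_g$ with $|g|=k-1$. For uniform $x\in W_e$, let $\mathcal B_e$ list the colors of the $(k-1)$-subtuples of $x$. Set
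$$h(\mathcal B)=\sum_e\mathbf H(\psi_e\mid\mathcal B_e)\le s^k\log N.$$

Suppose each coloring in $\mathcal B$ has at most $K$ colors. Define
$$m_K=L\cdot R_{k-1}(s,K,\nu/3k,\eta'),\qquad\tau=\eta(m_K)/2.$$
Start with $\mathcal B'=\mathcal B$. While some cylinder set $D\subseteq W_e$ has $\mathbf I(\psi_e;1_D\mid\mathcal B'_e)>\tau^2$, refine $\mathcal B'$ by the $k$ sets defining $D$. Each step at most doubles the number of colors and lowers $h$ by more than $\tau^2$. The process therefore stops with at most
$$K'=K\,2^{\lceil s^k\log N/\tau^2\rceil}$$
colors. If $h(\mathcal B)-h(\mathcal B')>(\nu/3)^2$, replace $\mathcal B$ by $\mathcal B'$ and begin a new round. Starting from the trivial system, after $O(s^k\nu^{-2}\log N)$ rounds we reach a pair $\mathcal B,\mathcal B'$ such that, for all $e$ and $D$,
$$\mathbf I(\psi_e;\mathcal B'_e\mid\mathcal B_e)\le(\nu/3)^2,\qquad\mathbf I(\psi_e;1_D\mid\mathcal B'_e)\le\tau^2.\tag{4.1}$$

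Fix $e$. For an atom $c$ of $\mathcal B_e$ or $\mathcal B'_e$, let $p_c$ be the distribution of $\psi_e$ on $c$. For each atom $c$ of $\mathcal B_e$, choose $\Psi_c:[L]\to[N]$ carrying the uniform distribution to within $N/L$ of $p_c$ in total variation. On each atom $c'\subseteq c$ of $\mathcal B'_e$, couple $\psi_e\sim p_{c'}$ with a uniform $U\in[L]$ so that
$$\mathbb P\big(\psi_e\ne\Psi_c(U)\big)\le d_{TV}(p_{c'},p_c)+N/L.$$
By (4.1) and Pinsker's inequality, the right side has average at most $\nu/(3\sqrt2)+\nu/3$.

Let $w_a(x)$ be the conditional probability that $U=a$, given $\psi_e(x)$ and the atom of $\mathcal B'_e$ containing $x$. This function has mean $1/L$ on every atom of $\mathcal B'_e$. By (4.1) and Pinsker's inequality again, every cylinder set $D$ satisfies
$$|\mathbb E(w_a-1/L)1_D|=|\mathbb E\,\mathrm{Cov}(w_a,1_D\mid\mathcal B'_e)|\le\tau.$$
Fact 3.2 now gives an $\eta(m_K)$-uniform coloring $\chi_e:W_e\to[L]$ such that $\psi_e$ agrees with a function of $(\mathcal B_e,\chi_e)$ outside a $2\nu/3$-fraction of $W_e$. Apply the induction hypothesis to $\mathcal B$, with parameters $\nu/3k$ and $\eta'$. This adds at most $\nu/3$ to the error. The final product $m$ is at most $m_K$, so all the colorings are $\eta(m)$-uniform.

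For the bound, note that $\eta'(m)\ge(ALm)^{-C}$ and $\log(AL)=O(y)$. By induction, $m_K\le L\cdot\mathrm{Ack}_{k-1}((y+\log K)^{O(1)})$. Hence $y+\log K'$ is at most a bounded iterate of $\mathrm{Ack}_{k-1}$ evaluated at $y+\log K$. There are $y^{O(1)}$ rounds, which gives the claim. ∎

**Corollary 4.3.** *Suppose $\mathcal H$ has bounded $\mathrm{VC}_k$-dimension, $\nu\in(0,1/2)$, and $\eta$ is non-increasing. Every sufficiently large $H\in\mathcal H$ has an $\eta(M)$-uniform decomposition of bounded size $M$, and a map $\Phi$ from polyads to $\{0,1\}$, such that all but $\nu|V|^{k+1}$ tuples $x$ lie in a polyad $P$ with $E(x)=\Phi(P)$. If $\eta(m)\ge(\nu/m)^C$, then $M\le\mathrm{Ack}_k(\nu^{-O_C(1)})$.*

*Proof.* Take an equipartition $W_1,\dots,W_s$ of $V$ with $s=\lceil1/\nu\rceil$. Let $\psi$ be as in Proposition 4.1. Apply Proposition 4.2 to the restrictions of $\psi$ to the sets $W_e$, with the function $m\mapsto\eta(sm)(2m)^{-k}$.

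The colorings of the $W_i$ give an equipartition of $V$ into $t=s\ell_1$ classes. If the classes indexed by $I$ lie in distinct $W_i$, let $\chi_I$ be the restriction of the corresponding $\chi_f$. Restriction multiplies the uniformity parameter by at most $(2\ell_1)^k$. Color the other $V_I$ uniformly at random. The resulting decomposition has size $M=sm$ and is $\eta(M)$-uniform.

An $O(\nu)$-fraction of tuples meets some $W_i$ twice. Order each remaining tuple by the indices of the $W_i$ it meets. Outside a further $O(\nu)$-fraction, its polyad determines the values of $\psi$ on its $k$-subtuples, and these determine $E$. Rescaling $\nu$ finishes the proof. ∎

Theorem 2.8 follows by taking $\nu=\epsilon^2/2$ and applying Markov's inequality.

## 5. $\mathrm{NFOP}_k$ properties admit base error

We now prove Theorem 2.6. We start from the decomposition of Corollary 4.3, which has many colors of $k$-tuples. On each face, these colors form the rows of a matrix of rank at most $d$. We merge them into $\ell$ good mixtures, leaving the bases unchanged. Finally we show that almost every base has become homogeneous.

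A distribution $q$ on the rows of a matrix is *$\beta$-good* if, in every column, either the rows with entry $0$ or the rows with entry $1$ have mass at most $\beta$. The following is a fractional form of an argument in [MS], for matrices with undefined entries.

**Lemma 5.1.** *Let $G$ have rank at most $d$, let $\beta\in(0,1/2)$, and let $\ell\ge\beta^{-(d+1)}$. Every distribution $p$ on the rows of $G$ is an average of $\ell$ distributions, each of which is $2\beta$-good.*

*Proof.* Let $r$ be a nonzero measure on the rows, and let $S$ be the set of all rows. Suppose the normalization of $r|_S$ is not $\beta$-good. Then some column has both its $0$-set and its $1$-set in $S$ of measure more than $\beta r(S)$. One of these two sets has smaller rank than $S$, since otherwise their trees could be joined below this column. Replace $S$ by that set and repeat. After at most $d$ steps we obtain a $\beta$-good distribution $q'$ with $\beta^d\|r\|_1\,q'\le r$ pointwise.

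Start with $r=p$. Choose $q'$ as above and subtract $(1-\beta)q'/\ell$ from $r$, doing this $\ell$ times in all. The subtraction is always possible, because $\|r\|_1\ge\beta$ throughout and $\beta^{d+1}\ge1/\ell$. This yields $q'_1,\dots,q'_\ell$ and a remainder $\beta q''$, where $q''$ is a distribution. Take $q_a=(1-\beta)q'_a+\beta q''$. ∎

*Proof of Theorem 2.6.* Choose $f_0:[n_0]^k\to\{0,1\}^{d+1}$ such that no member of $\mathcal H$ contains an $f_0$-copy of $\mathsf T_{d+1}$. With $\ell$ as in the statement, set
$$\beta=\frac{\epsilon}{16k},\qquad\theta=\frac1{2(d+1)n_0^k},\qquad\rho=\frac{\theta\beta}{2\ell^{k+1}},\qquad\nu=\frac{\delta\rho}2.$$
Apply Corollary 4.3 with $\nu$ and the function $m\mapsto\eta(\ell m)(\nu/m)^{C_1}$, where $C_1=C_1(\mathcal H)$ is large. Let $M_1$ be the size of the resulting decomposition, $\eta_1$ its uniformity parameter, and $L$ its number of colors of $k$-tuples.

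Call a tuple of a polyad $P$ *wrong* if $E$ differs from $\Phi(P)$ on it. Call $P$ *clean* if at most a $\theta$-fraction of its tuples are wrong.

Let $c\subseteq V_I$ be a face. A *corner* over $c$ consists of an index $j\notin I$ and a color for each set $I'\cup\{j\}$, where $I'\subseteq I$ and $1\le|I'|\le k-1$. Together with $c$, a color $\alpha\in[L]$ and a corner $\xi$ determine a polyad $P$. Set $G_c(\alpha,\xi)=\Phi(P)$ if $P$ is clean, and $G_c(\alpha,\xi)=*$ otherwise.

**Claim 5.2.** *Each $G_c$ has rank at most $d$.*

Suppose rows $\alpha_\lambda$ and columns $\xi_\sigma$ form a tree of depth $d+1$. Choose independently $n_0$ random vertices from each $V_i$ with $i\in I$, forming a grid. For each $\sigma$, choose a random vertex $z_\sigma$ from the class named by $\xi_\sigma$. Impose the following color conditions.

- Crossing sets of between $2$ and $k-1$ grid vertices have the colors prescribed by $c$.
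- The grid tuple $x_j$, for $j\in[n_0]^k$, has color $\alpha_{f_0(j)}$.
- Sets consisting of $z_\sigma$ and between $1$ and $k-1$ crossing grid vertices have the colors prescribed by $\xi_\sigma$.

Let $\pi\ge M_1^{-O(1)}$ be the product, over all these conditions, of the reciprocal of the number of colors. By Lemma 3.1, the conditions all hold with probability $\pi\pm O(\eta_1)$.

Suppose $\sigma$ is a proper initial segment of $f_0(j)$. The conditions place $(x_j,z_\sigma)$ in a clean polyad. Apply Lemma 3.1 with $w$ the indicator that $(x_j,z_\sigma)$ is a wrong tuple of this polyad, and with $\mathcal G$ the conditions not contained in these $k+1$ variables. It shows that the conditions all hold and $(x_j,z_\sigma)$ is wrong with probability at most $\theta\pi+O(\eta_1)$.

There are $(d+1)n_0^k=1/(2\theta)$ such pairs $(j,\sigma)$. Hence, with positive probability, the conditions hold and none of these tuples is wrong. This gives an $f_0$-copy of $\mathsf T_{d+1}$, a contradiction. The claim is proved.

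By Lemma 5.1, for each face $c$ the uniform distribution on $[L]$ is an average of distributions $q_{c,1},\dots,q_{c,\ell}$ that are $2\beta$-good for $G_c$. Recolor the $k$-tuples independently. A tuple of $c$ with old color $\alpha$ receives the new color $a$ with probability
$$w_c(a\mid\alpha)=Lq_{c,a}(\alpha)/\ell.$$
Since $\sum_\alpha w_c(a\mid\alpha)=L/\ell$, the probability of the new color $a$, minus $1/\ell$, is the function
$$\sum_c1_c\sum_\alpha w_c(a\mid\alpha)\big(1_{\chi_I=\alpha}-1/L\big).$$
Faces are cylinder sets, so this function has $\|\cdot\|_\square$-norm at most $M_1^{O(1)}\eta_1$. By Fact 3.2, with high probability the new decomposition is $\eta(\ell M_1)$-uniform. Its size $M$ is at most $\ell M_1$, so it is $\eta(M)$-uniform. The bound on $M_0$ follows from Corollary 4.3.

By Markov's inequality, all but a $(\nu+\nu/\rho)$-fraction of tuples lie in bases in which at most a $\rho$-fraction of tuples are wrong. Since $\nu+\nu/\rho\le\delta$, it suffices to show that every such base $B$ is now $\epsilon$-homogeneous.

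Let $c_0,\dots,c_k$ be the faces of $B$. The old polyads $P_\alpha\subseteq B$ are indexed by $\alpha\in[L]^{k+1}$. By Lemma 3.1, each has size $(1\pm\beta)|B|L^{-(k+1)}$. Let $e(\alpha)$ be the proportion of wrong tuples in $P_\alpha$. The uniform average of $e$ is then at most $2\rho$.

Fix a new polyad $P\subseteq B$, with colors $a_0,\dots,a_k$, and let $q=\bigotimes_iq_{c_i,a_i}$. The expected size of $P\cap P_\alpha$ is
$$|P_\alpha|\prod_iw_{c_i}(a_i\mid\alpha_i)=(1\pm\beta)\,|B|\,\ell^{-(k+1)}q(\alpha).\tag{5.1}$$
The distribution $q$ is at most $\ell^{k+1}$ times the uniform one. Therefore $\mathbb E_qe\le\theta\beta$, and the unclean polyads have $q$-measure at most $\beta$.

Regard $\Phi$ as a function of $\alpha\sim q$. Fixing all coordinates except the $i$th determines a corner over $c_i$. By goodness, the conditional variance of $\Phi$ is at most $2\beta$ plus the conditional probability of an unclean polyad. The Efron–Stein inequality gives
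$$\mathrm{Var}_q\Phi\le3(k+1)\beta.$$
Thus $\Phi$ takes a single value outside a set of $q$-measure $6(k+1)\beta$. By (5.1) and Fact 3.2, with high probability $E$ differs from this value on at most a fraction
$$\frac{1+\beta}{1-\beta}(6k+7)\beta+o(1)\le\epsilon$$
of $P$. There are boundedly many polyads, so a single recoloring works for all of them. ∎

## 6. The converse and the lower bounds

### 6.1. A test for irregularity

From now on, $\gamma$ is a small parameter and $C_0\ge2^{k+1}$ is a large constant. A decomposition is *fine* if it is $(\epsilon/\Lambda)^{C_0}$-uniform. We always take $\epsilon$ sufficiently small. Constants, including $C_0$, may depend on $d$ in Section 6.3 and on $p$ in Section 7.

Let $P\subseteq V_J$ be a polyad of a fine decomposition. We consider two kinds of *test sets*.

- A box $D\subseteq V_J$ has *weight* $|D|/|V_J|$.
- Let $Q$ be the top cell of $P$ over $J\setminus\{j\}$. For $Q'\subseteq Q$ and $S\subseteq V_j$, the set $Q'\times S$ has *weight* $|Q'||S|/(|Q||V_j|)$.

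Both are cylinder sets. By Lemma 3.1, the proportion of $P$ in a test set is its weight, up to an error $O(\epsilon^{C_0})$. Similarly, a box meets each face and each top cell in the expected proportion, up to the same error.

**Lemma 6.1.** *Suppose two cylinder sets each contain more than $2\epsilon|P|$ tuples of $P$, one lies inside $E$, and the other is disjoint from $E$. Then $P$ is not $\epsilon$-regular. In particular, this applies to two such test sets of weight at least $4\epsilon$.*

*Proof.* If $d_P\le1/2$, the first set violates regularity. Otherwise the second does. ∎

Write $V(v)$ for the class containing $v$. A set $S$ is *$\gamma$-rich at $v$* if $|S\cap V(v)|\ge\gamma|V(v)|$, and "rich" means $\gamma$-rich. Summing over classes gives two facts.

- **(R1)** $S$ is rich at all but $\gamma|V|$ of its elements.
- **(R2)** If $S$ is linearly ordered, then for all but $2\gamma|V|+2t$ elements $v\in S$, both $\{u\in S:u<v\}$ and $\{u\in S:u>v\}$ are rich at $v$.

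### 6.2. Proof of Theorem 2.5

By Corollary 3.4 and Theorem 2.6, it remains to show that a property with $\mathrm{FOP}_k$ does not admit base error. Fix a small $\gamma=\gamma(k)$, and take $\delta=\gamma$ and $\epsilon\le\gamma^{k+2}/8$. Fix $M_0$, and let $n\to\infty$.

Choose $f:[n]^k\to[n]$ uniformly at random. With high probability:

- $f$ is surjective;
- no two parallel $(k-1)$-dimensional sections of $f$ coincide;
- $\|1_{f\le b}-b/n\|_\square=o(1)$ for all $b$, by the argument for Fact 3.2.

Take an $f$-copy of the half-graph on $[n]\times[n]$. By the first two properties, its sides $X_1,\dots,X_k$ and the set $Z=\{z_b:b\in[n]\}$ each have $n$ elements. Let $H\in\mathcal H$ be induced on their union. Suppose $H$ has a fine decomposition of size at most $M_0$ with $(\epsilon,\delta)$-base error.

Choose $x\in\prod X_i$ and $b\in[n]$ independently and uniformly. By (R1) and (R2), the following all hold with probability $1-O(\gamma)$:

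- the tuple $(x,z_b)$ lies in an $\epsilon$-regular base;
- each $X_i$ is rich at $x_i$;
- both $\{z_{b'}:b'<b\}$ and $\{z_{b'}:b'>b\}$ are rich at $z_b$.

Fix a crossing $x$ with each $X_i$ rich at $x_i$. Let $Q_1,\dots,Q_\ell$ be the top cells in its face, and put $Q'_a=Q_a\cap\prod_i(X_i\cap V(x_i))$. Then $|Q'_a|\ge\gamma^k|Q_a|/2$. Say that $b$ *cuts* $Q'_a$ if each of $\{f<b\}$ and $\{f\ge b\}$ contains a $\gamma$-fraction of $Q'_a$.

The values $b$ that cut $Q'_a$ form an interval, possibly empty. After adding one point, this interval contains the values of $f$ on a $(1-2\gamma)$-fraction of $Q'_a$. The union $\bigcup_aQ'_a$ is a cylinder set of density bounded away from zero, so $f$ is asymptotically equidistributed on it. Hence these $\ell$ intervals cover $(1-2\gamma-o(1))n$ integers.

So for some $(x,b)$ satisfying the three conditions above, $b$ cuts some $Q'_a$. The test sets
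$$(Q'_a\cap\{f\ge b\})\times\{z_{b'}\in V(z_b):b'<b\}\quad\text{and}\quad(Q'_a\cap\{f<b\})\times\{z_{b'}\in V(z_b):b'>b\}$$
have weight at least $\gamma^{k+2}/2\ge4\epsilon$. The first lies inside $E$ and the second is disjoint from $E$. By Lemma 6.1, the base of $(x,z_b)$ is not $\epsilon$-regular, a contradiction. ∎

### 6.3. The exponent $d+1$ is optimal

Fix $d\ge1$. For $r\ge2$, consider the complete $r$-ary tree with its root at depth $0$ and its leaves at depth $d$. Every node counts as its own ancestor. Define a matrix $G_r$ whose columns are the nodes, and whose rows are the leaves together with one zero row. Set $G_r(\lambda,v)=1$ if $v$ is an ancestor of the leaf $\lambda$, and $G_r(\lambda,v)=0$ otherwise.

By downward induction, the leaves below a node of depth $j$ form a set of rank $d-j$. Every column of $G_r$ has a side of rank at most $d-1$: the $0$-side for the root, and the $1$-side for any other node. Hence $G_r$ has rank exactly $d$.

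Let $\mathcal H_d$ consist of the following hypergraphs. The vertex set has parts $X_1,\dots,X_k,Y,Z$, which may be empty. We choose $r\ge2$, a map $f$ from $\prod X_i$ to the rows of $G_r$, a map $\tau$ from $Z$ to its columns, and a $k$-partite $k$-graph $\Gamma$ on $Y,X_2,\dots,X_{k-1},Z$. The edges are:

- the tuples $(x_1,\dots,x_k,z)$ with $G_r(f(x),\tau(z))=1$;
- the tuples $(y,x_2,\dots,x_k,z)$ with $(y,x_2,\dots,x_{k-1},z)\in\Gamma$.

**Lemma 6.2.** $d(\mathcal H_d)=d$.

*Proof.* The property encodes $G_r$, so $d(\mathcal H_d)\ge d$. Suppose it encodes $\mathsf T_{d+1}$, and apply Lemma 3.3. The resulting parts $P_i$ are $k$ of the $k+1$ parts used by one of the two types of edge.

Slices between $X_1$ and $Z$, between $X_k$ and $Z$, and between $X_k$ and $Y$ have bounded rank. So none of these pairs occurs among the $P_i$. Two cases remain. If the parts are $X_1,\dots,X_k$, the completion has rank at most $d$. If they are $Y,X_2,\dots,X_{k-1},Z$, all its nonzero columns are equal, so it has rank at most $1$. Both cases are impossible. ∎

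*Proof of Theorem 2.7(a).* Fix a small $\gamma=\gamma(k,d)$, take $\delta\le\gamma$, and let $r=\lfloor\gamma^{k+1}/(96d\epsilon)\rfloor$. Let all $k+2$ parts have size $n$, where $n\to\infty$ through suitable multiples. Choose the data as follows.

- The values of $f$ are independent with distribution $p$, which gives mass $r^{-(d+1)}$ to each leaf and $1-1/r$ to the zero row. We fix an outcome satisfying Fact 3.2.
- For uniform $z\in Z$, the node $\tau(z)$ has a uniform depth, and is uniform given its depth.
- Each $y\in Y$ is labeled by a set $S(y)$ of nodes, with all sets used equally often. The $k$-graph $\Gamma$ is defined by the condition $\tau(z)\in S(y)$.

Consider a fine decomposition of size at most $M_0$ with $(\epsilon,\delta)$-base error.

*Step 1: the vertex classes separate the values of $\tau$.* Let $Z'$ be the set of $z\in Z$ such that $\tau^{-1}(\tau(z))$ is not rich at $z$. We claim that $|Z'|=O(\gamma n)$.

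Suppose $Z'$ is $8\gamma$-rich at $z$. Then each value of $\tau$ accounts for less than $1/8$ of $Z'\cap V(z)$. Let $Y_z$ be the set of $y$ for which between $1/4$ and $3/4$ of $Z'\cap V(z)$ is mapped by $\tau$ into $S(y)$. By Chebyshev's inequality, $|Y_z|\ge n/2$.

Choose $(y,x_2,\dots,x_k,z)$ uniformly from $Y\times X_2\times\dots\times X_k\times Z$. By (R1), with probability at least $|Z'|/2n-O(\gamma)$ the following all hold: $Z'$ is $8\gamma$-rich at $z$, the set $Y_z$ is rich at $y$, each $X_i$ is rich at $x_i$, and the tuple lies in an $\epsilon$-regular base.

Suppose this event occurs. Inside the product of the $k+1$ classes, consider the box cut out by $Y_z,X_2,\dots,X_k,Z'$. Split it according to whether the coordinates $y',z'$ satisfy $\tau(z')\in S(y')$. This gives two cylinder sets, one inside $E$ and one disjoint from $E$. Each is a disjoint union of $O(r^d)$ boxes of total weight at least $2\gamma^{k+1}$. Each therefore contains a proportion $2\gamma^{k+1}-O(r^d\epsilon^{C_0})>2\epsilon$ of every polyad of the base, contradicting Lemma 6.1. So the event has probability zero, and the claim follows.

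*Step 2: a small $\ell$ is impossible.* Suppose $\ell\le r^{d+1}/6$. Fix a crossing $x\in\prod X_i$ with each $X_i$ rich at $x_i$, and define $Q_a$ and $Q'_a$ as in Section 6.2. Let $q_a$ be the distribution of $f$ on $Q'_a$.

The distribution of $f$ on $\bigcup_aQ'_a$ is $(1+o(1))p$. It is an average of the $q_a$ with weights at least $1/(2\ell)$. Hence $q_a(\lambda)\le3\ell r^{-(d+1)}\le1/2$ for every leaf $\lambda$.

Put $\beta=1/(12dr)$, and write $q_a(v)$ for the mass of the leaves below a node $v$. Call $v$ *cutting* if $\beta\le q_a(v)\le1-\beta$ for some $a$. Let $U$ be the set of leaves with no cutting ancestor.

Fix $a$. Every $\lambda\in U$ has $q_a(\lambda)<\beta$, so it has a highest ancestor $v$ with $q_a(v)<\beta$. Either $v$ is the root, or its parent has mass more than $1-\beta$. There is at most one such parent at each depth, and there are none unless $q_a(\mathrm{root})>1/2$. Therefore
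$$q_a(U)\le\beta+2dr\beta\,q_a(\mathrm{root}).$$
Averaging over $a$ gives $p(U)\le(1/4+o(1))/r$, so $U$ contains fewer than half of the leaves. Summing over depths, $\tau(z)$ is cutting for at least a $1/(2d+2)$-fraction of the $z\in Z$.

Since $\gamma$ is small, there is a tuple $(x,z)$ in an $\epsilon$-regular base such that each $X_i$ is rich at $x_i$, we have $z\notin Z'$, and $\tau(z)$ is cutting for $x$, witnessed by some $a$. Split $Q'_a$ according to the column $\tau(z)$, and take the product of each piece with $\tau^{-1}(\tau(z))\cap V(z)$. The two resulting test sets have weight at least $\beta\gamma^{k+1}/2\ge4\epsilon$. This contradicts Lemma 6.1. Hence $\ell>r^{d+1}/6$. ∎

### 6.4. The Ackermann level is optimal

We recall the definitions of [MoS]. A bipartite graph on $(A,B)$ is *$\langle\delta\rangle$-regular* if all $A'\subseteq A$ and $B'\subseteq B$ of relative size at least $\delta$ span at least half of its density.

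A *$(k-1)$-partition* consists of a vertex partition and, for $2\le j\le k-1$, a partition of the crossing $j$-sets into cells. All the sets in a $j$-cell have their corresponding $(j-1)$-subsets in the same $(j-1)$-cells. Suppose the vertex partition refines the $k$ classes of a $k$-partite $k$-graph $F$. The $(k-1)$-partition is *$\langle\delta\rangle$-regular for $F$* if the following hold.

1. For $2\le j\le k-1$, every $j$-cell is $\langle\delta\rangle$-regular as a bipartite graph between any one of its vertex parts and the opposite $(j-1)$-cell.
2. For each $i\in[k]$, after changing at most $\delta|F|$ edges, $F$ is $\langle\delta\rangle$-regular between every vertex part in the $i$th class and every $(k-1)$-cell on the other classes.

**Theorem 6.3 (Moshkovitz–Shapira [MoS]).** *Let $\delta_0=2^{-16^k}$. For every $s$, there are a $k$-partite $k$-graph $F$ of density at least $2^{-s-k}$ and a vertex partition $\mathcal V_0$ with at most $2^{200}k$ parts such that the following holds. Every $\langle\delta_0\rangle$-regular partition for $F$ whose vertex partition refines $\mathcal V_0$ has at least $\mathrm{Ack}_k(s)$ vertex parts.*

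In their construction the $k$ vertex classes have a common size $m$. The partition into singletons is regular, so $km\ge\mathrm{Ack}_k(s)$.

*Proof of Theorem 2.7(b).* Let $s=\lfloor\frac13\log_2(1/\epsilon)\rfloor$ and $\gamma=2\sqrt\epsilon$. Define $H\in\mathcal H_d$ by taking $X_1=\emptyset$, letting $\Gamma$ be a balanced blow-up of $F$ with parts of size $n$, and taking $|X_k|=n$. Here $n$ is arbitrarily large. Suppose $H$ has a decomposition as in (b), with $M<\mathrm{Ack}_k(s-1)$. For small $\epsilon$ we then have $m\ge(M/\epsilon)^C$.

By (R1), all but $O(\gamma n^k)$ transversal $k$-tuples of the parts of $\Gamma$ lie in a face of an $\epsilon$-regular base whose remaining class has a $\gamma$-fraction of its vertices in $X_k$. Let $Q$ be a top cell in such a face, and let $Q'$ be its trace on the parts of $\Gamma$, for a given matching of classes with parts. Since $\gamma^2=4\epsilon$, Lemma 6.1 gives
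$$\min\{|Q'\cap\Gamma|,\,|Q'\setminus\Gamma|\}<\gamma|Q|.$$
Hence $\Gamma$ differs in $O(\gamma n^k)$ tuples from a union $\Gamma^*$ of such traces.

Choose one copy of each vertex of $F$ at random, and identify $F$ with the resulting sample. The expected number of sampled tuples on which $F$ and $\Gamma^*$ differ is $O(\gamma m^k)$.

Next we check that uniformity survives sampling. For a function $g$ of $j$ variables with $|g|\le1$, put
$$\mathrm{Oct}(g)=\mathbb E_{x^0,x^1}\prod_{\omega\in\{0,1\}^j}g(x_1^{\omega_1},\dots,x_j^{\omega_j}).$$
We use the standard inequalities $\|g\|_\square^{2^j}\le\mathrm{Oct}(g)\le2^j\|g\|_\square$. Consider the $M^{O(1)}$ functions $1_{\chi_I=a}-1/\ell_{|I|}$, each restricted to a product of distinct parts of $\Gamma$ and extended by zero outside $V_I$. Sampling changes the expected value of $\mathrm{Oct}$ by $O(1/m)$, since only terms with a repeated vertex of $F$ are affected. By Markov's inequality, we may fix a sample on which $F$ and $\Gamma^*$ differ in $O(\gamma m^k)$ tuples, and all these functions have $\|\cdot\|_\square$-norm at most $M^{O(1)}(\epsilon/M)^{C/2^k}$.

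Partition the vertices of $F$ by the common refinement of its $k$ classes, $\mathcal V_0$, and the $V_i$. Call a part *small* if it has fewer than $\gamma m/(2^{200}kt)$ vertices. Small parts cover $O(\gamma m)$ vertices in all.

Call a tuple of parts *proper* if none of them is small, they lie in distinct classes of $F$, and they lie in distinct $V_i$. On a proper tuple of parts, use the inherited coloring. For large $C$, this coloring is $(\epsilon/M)^{C_0}$-uniform. On any other tuple of parts, use a single color. Define $j$-cells, for $j\le k$, by prescribing the colors of all subtuples.

Consider a $j$-cell as a bipartite graph between one of its vertex parts $W$ and the opposite $(j-1)$-cell. Let $\pi$ be the product of the reciprocals of the numbers of colors on the subtuples involving $W$. By Lemma 3.1, the density between any two subsets of relative size at least $\delta_0$ is $(1\pm1/4)\pi$. So every $j$-cell is $\langle\delta_0\rangle$-regular, and so is every union of $k$-cells between a vertex part and a $(k-1)$-cell.

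The restriction of $\Gamma^*$ to proper tuples of parts is a union of $k$-cells. It differs from $F$ in $O(\sqrt\epsilon\,m^k)\le\delta_0|F|$ tuples. We have thus built a $\langle\delta_0\rangle$-regular partition for $F$ that refines $\mathcal V_0$ and has $O(t)<\mathrm{Ack}_k(s)$ vertex parts. This contradicts Theorem 6.3. ∎

## 7. Face error

*Proof of Theorem 2.9.* Let $X_0,\dots,X_k$ be the parts of a copy of $\mathrm{HP}(n)$ or $\mathrm{GS}_p(n)$, and let $H\in\mathcal H$ be induced on their union. Fix a small constant $\gamma$, and take $\epsilon$ and $\delta$ much smaller. Suppose $H$ has a fine decomposition of size at most $M_0$ with $(\epsilon,\delta)$-face error, where $n\to\infty$.

Call $x\in\prod X_i$ *split* if $\prod V(x_i)$ contains two boxes of weight at least $4\epsilon$, one inside $E$ and one disjoint from $E$. By Lemma 6.1, a split tuple has a $k$-subtuple among the $\delta|V|^k$ exceptional ones.

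We will construct a random $x$ that is split with probability at least $1/2$, and whose marginal on any $k$ coordinates has a density of bounded $L^2$-norm with respect to the uniform measure. The Cauchy–Schwarz inequality then gives $1/2\le O(\sqrt\delta)$, a contradiction.

**The hyperplane example.** Choose $x_1,\dots,x_k$ uniformly from $[\lfloor n/k\rfloor]$, and let $x_0$ be their sum. Every marginal on at most $k$ coordinates has bounded density. By (R2), with probability $1-O(\gamma)$, for every $i$ the elements of $X_i$ on either side of $x_i$ form a set that is rich at $x_i$. Decreasing $x_0$ and increasing the other coordinates gives a box inside $E$. The reverse gives a box disjoint from $E$. Both have weight at least $\gamma^{k+1}$.

**The Green–Sanders example.** Let $\mu$ be the uniform measure on $\mathbb F_p^n$, and let $A$ be the set of vectors whose first nonzero coordinate is $1$. A *ball of depth $j$* is a set obtained by prescribing the first $j$ coordinates.

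A *trace* is a set $T=V_j\cap X_i$ with $|T|\ge\gamma|V_j|$. Traces cover all but an $O(\gamma)$-fraction of each $X_i$. Let $B(T)$ be the smallest ball containing at least $(1-\gamma)|T|$ points of $T$. Its depth $\sigma(T)$ is less than $n$ when $n$ is large.

**Claim 7.1.** *There are a ball $C(T)\subseteq-B(T)$ of depth $\sigma(T)+1$ and sets $T_0,T_1\subseteq T$, each of size at least $\gamma|T|/4p$, such that $T_1+C(T)\subseteq A$ and $(T_0+C(T))\cap A=\emptyset$.*

Let $B'$ be a child of $B=B(T)$ containing the most points of $T$. It contains at least $(1-\gamma)|T|/p$ of them. By minimality of $B$, it misses more than $\gamma|T|$ of them.

Suppose first that $|T\setminus B|\ge\gamma|T|/2$. For $x\in T\setminus B$ and $s\in-B$, whether $x+s\in A$ depends only on $x$. So at least $\gamma|T|/4$ such $x$ give the same answer. Choose $C(T)$ so that coordinate $\sigma(T)+1$ of $B'+C(T)$ is $1$ or $2$, whichever gives the opposite answer.

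Otherwise, a second child $B''$ contains at least $\gamma|T|/2p$ points of $T$. Any two distinct elements of $\mathbb F_p$ can be translated to a pair $\{1,u\}$ with $u\notin\{0,1\}$. Choose $C(T)$ to perform this translation on the last prescribed coordinates of $B'$ and $B''$. This proves the claim.

Put $\kappa=1/(4k)$. Let $j_0$ be least such that, in some $X_i$, the traces with $\sigma(T)\le j_0$ cover a set $U$ of measure at least $\kappa$. By symmetry we may assume $i=0$. Choose $x_0$ uniformly from $U$, and let $T$ be its trace. Then choose $x_1,\dots,x_k$ uniformly subject to $x_1+\dots+x_k\in C(T)$.

Since $k\ge2$, each $x_i$ with $i\ge1$ is uniform. By minimality of $j_0$, with probability at least $1-\kappa-O(\gamma)$ it lies in a trace $T^i$ with $\sigma(T^i)\ge j_0$, and also in $B(T^i)$. Outside a further event of probability at most $p\gamma$, the ball of depth $j_0+1$ around $x_i$ then contains at least $\gamma|T^i|$ points of $T^i$.

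With probability at least $1/2$, this holds for all $i\ge1$. The sum of these $k$ balls lies in $C(T)$, because $j_0\ge\sigma(T)$. Together with $T_0$ and $T_1$, their intersections with the $T^i$ give two boxes of weight at least $\gamma^{2k+2}/4p$. So $x$ is split.

A marginal omitting some $x_i$ with $i\ge1$ has density at most $1/\kappa$. The marginal omitting $x_0$ has density $h(x_1+\dots+x_k)$, where
$$h\le\frac p\kappa\sum_{T\subseteq U}\frac{\mu(T)}{\mu(B(T))}\,1_{-B(T)}.$$
The traces in $X_0$ are disjoint, so every ball $B$ satisfies $\sum_{B(T')\subseteq B}\mu(T')\le2\mu(B)$. Any two balls are nested or disjoint. As in the Carleson embedding theorem, it follows that
$$\|h\|_2^2\le\frac{2p^2}{\kappa^2}\sum_T\frac{\mu(T)}{\mu(B(T))}\sum_{B(T')\subseteq B(T)}\mu(T')\le\frac{4p^2}{\kappa^2}.$$
This completes the proof. ∎

Finally, no slice of $\mathrm{HP}(n)$ contains an induced matching with two edges. By Lemma 3.3, the hereditary property generated by these hypergraphs has tree dimension $0$. It therefore admits base error but not face error.
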